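\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\keywords{Dirichlet series, degree, P\'olya--Carlson theorem, Gevrey expansions, Hankel determinants}
\subjclass[2020]{Primary: 11M41, 30B50. Secondary: 30B10, 30D15}

\begin{document}
\title[Integrality and the degree of a Dirichlet series]{Integrality and the degree of a Dirichlet series: a gap theorem without functional equations}
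\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F(s)=\sum a_nn^{-s}$ be a Dirichlet series with integer coefficients that continues meromorphically to $\C$ with finitely many poles. Define its degree by growth, as the upper limit of $\log^+\max_{|s|=r}|F(s)|/(r\log r)$. We show that the finite degrees that occur are exactly $0$, $1$, and the real numbers $d\geq 2$, and we classify the series of degree $0$ and $1$. No functional equation or Euler product is assumed. The proof rests on a form of the P\'olya--Carlson theorem in which analytic continuation is replaced by Gevrey regularity along one radius, with an optimal exponent.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The most basic invariant of an $L$-function is its degree. It is usually read off from the gamma factors in the functional equation, but it also governs two things that make sense for any analytic function: how fast the function grows and how many zeros it has. One may therefore ask which of the known restrictions on the degree really depend on the functional equation.

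Selberg \cite{Sel92} introduced an axiomatic class of $L$-functions in which the degree is conjectured to be always an integer. Richert \cite{Ric57} and Conrey and Ghosh \cite{CG93} excluded degrees in $(0,1)$. Kaczorowski and Perelli classified the functions of degree $1$ in \cite{KP99} and excluded degrees in $(1,2)$ in \cite{KP11}. Balasubramanian and Raghunathan \cite{BR20} have since treated the interval $(1,2)$ for a larger class of series. All of these arguments start from a functional equation.

Murty \cite{Mur07} proposed replacing the functional equation by growth conditions; see also Dixit \cite{Dix19}. If $F(s)=\sum_{n\geq1}a_nn^{-s}$ converges in a half-plane and continues meromorphically to $\C$ with finitely many poles, we put
$$M_F(r)=\max_{|s|=r}|F(s)|,\qquad d(F)=\limsup_{r\to\infty}\frac{\log^+M_F(r)}{r\log r}\in[0,\infty],$$
and call $d(F)$ the \emph{degree} of $F$. It is unchanged by a translation of $s$, and by Stirling's formula it agrees with the usual degree on the Selberg class. The question is whether the gap $(1,2)$ survives without the functional equation. For arbitrary complex coefficients it does not, since $\sum \exp(-n^{1/d})n^{-s}$ has degree $d$ for every $d>1$. The $L$-functions of number fields, Artin representations, holomorphic newforms and algebraic varieties, however, have algebraic integer coefficients in their arithmetic normalization. In this paper we answer the question for all series with such coefficients.

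Throughout, $K\subset\C$ is a number field with ring of integers $\cO_K$, and $\Vert a\Vert$ is the largest modulus of a conjugate of $a\in K$. We call a Dirichlet series \emph{integral} if, for some $K$, its coefficients lie in $\cO_K$ and $\Vert a_n\Vert$ is bounded by a polynomial in $n$. For $K=\Q$ this says only that the coefficients are integers and that the series converges somewhere. A sequence $(a_n)$ is \emph{eventually quasipolynomial} if there are $q\geq1$ and polynomials $P_1,\ldots,P_q$ such that $a_n=P_b(n)$ for all large $n\equiv b\pmod q$. Our main result is the following.

\begin{theorem}\label{thm:main}
The following hold.
\begin{itemize}
\item[(a)] Let $F(s)=\sum a_nn^{-s}$ be an integral Dirichlet series that continues meromorphically to $\C$ with finitely many poles. Then exactly one of the following is true:
\begin{itemize}
\item[(i)] $a_n=0$ for all large $n$, and $d(F)=0$;
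\item[(ii)] $(a_n)$ is eventually quasipolynomial but not eventually zero, and $d(F)=1$;
\item[(iii)] $(a_n)$ is not eventually quasipolynomial, and $d(F)\geq2$.
\end{itemize}
\item[(b)] Every real number $d\geq2$ is the degree of an entire Dirichlet series with coefficients in $\{-1,0,1\}$.
\end{itemize}
\end{theorem}

\begin{remark}
In case (ii), $F$ is a Dirichlet polynomial plus a linear combination of the shifted Hurwitz zeta functions $q^{-s}\zeta(s-j,b/q)$. Some hypothesis on the conjugates of $a_n$ is needed: the coefficients $(\sqrt2-1)^{\lfloor n^{1/d}\rfloor}$ give degree $d$ for every $d>1$. Since integrality is essential, the theorem does not contain the result of \cite{KP11} for general complex coefficients. Furmaniak \cite{Fur26} asks about the gap $(1,2)$ for a different invariant, defined by growth on vertical lines, and we make no claim about that invariant.
\end{remark}

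Theorem~\ref{thm:main} also gives a sharp lower bound for the number of zeros.

\begin{corollary}\label{cor:zeros}
Let $F$ be as in Theorem~\ref{thm:main}(a). Suppose that $F$ has finite order and that $(a_n)$ is not eventually quasipolynomial. For $c\in\C$, let $n_c(r)$ be the number of zeros of $F-c$ in $|s|\leq r$, counted with multiplicity. Then
$$\limsup_{r\to\infty}\frac{n_c(r)}{r\log r}\geq\frac2\pi .$$
\end{corollary}

\begin{remark}
Equality holds for $F=\zeta^2$ and $c=0$. For a wide class of Dirichlet series with complex coefficients, Bombieri and Perelli \cite{BP01} gave a lower bound essentially of order $r$ for the number of zeros and poles.
\end{remark}

We deduce Theorem~\ref{thm:main}(a) from a result on power series. The P\'olya--Carlson theorem \cite{Car21,Pol28} says that a series in $\Z[[z]]$ that converges in the unit disk is rational as soon as it is analytic at one boundary point. A divergent asymptotic expansion along one radius turns out to be enough, provided that it does not diverge too fast.

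\begin{definition}\label{def:class}
Let $d>0$. A function $h:(0,1]\to\C$ has an \emph{expansion of class $d$} if there are a finite linear combination $E(t)$ of functions $t^\rho(\log t)^j$, with $\rho\in\C$ and integers $j\geq0$, complex numbers $c_0,c_1,\ldots$, and a constant $C\geq1$ such that
\begin{equation}\label{eq:class}
\Bigl|h(t)-E(t)-\sum_{j<k}c_jt^j\Bigr|\leq (Ck^{d-1}t)^k\qquad(k\geq1,\ 0<t\leq1).
\end{equation}
\end{definition}

By Taylor's formula, this holds with $E=0$ if $h$ lies in the Gevrey class of order $d$ on $[0,1]$, that is, if $|h^{(k)}|\leq A^{k+1}k!^d$ for some $A$ and all $k$.

\begin{theorem}\label{thm:onepoint}
Let $d\geq1$ and $\alpha>0$ satisfy $d(1+\alpha)<2$. Let $f(z)=\sum a_nz^n\in\cO_K[[z]]$ with $\log^+\Vert a_n\Vert=O(n^\alpha)$. If $f(e^{-t})$ has an expansion of class $d$, then $f$ is a rational function whose finite poles are roots of unity.
\end{theorem}

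\begin{remark}
The conclusion fails whenever $d>1$ and $d(1+\alpha)>2$; see Proposition~\ref{prop:sharp}. The closest earlier results known to us concern bounded or finitely valued sequences. Borwein, Erd\'elyi and K\'os \cite{BEK99} and G\"unt\"urk \cite{Gun05} studied how small a power series with bounded integer coefficients can be near $z=1$. Borichev, Sodin and Weiss \cite{BSW18} proved that a finitely valued stationary process is periodic if its spectral measure has a sufficiently deep zero.
\end{remark}

The paper is organized as follows. Section~\ref{sec:prelim} collects the facts we need about Hankel determinants, two estimates from function theory, and two results on the growth of general Dirichlet series. In \S\ref{sec:proof} we prove Theorem~\ref{thm:onepoint}, and then Theorem~\ref{thm:main} and its corollary. We follow P\'olya's determinant method \cite{Pol28}. The new point is that, as far as its first $2N$ coefficients are concerned, $f$ behaves as though it continued across an arc of length about $N^{1/d-1}$. This saves a factor $\exp(-cN^{2/d})$ in the $N$th Hankel determinant. Section~\ref{sec:conclude} shows that the exponent in Theorem~\ref{thm:onepoint} is optimal and lists some questions that we leave open.

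\section{Preliminary results}\label{sec:prelim}

\subsection{Hankel determinants}
For $f(z)=\sum_{n\geq0}a_nz^n\in K[[z]]$, let
$$\Delta_N(f)=\det(a_{i+l})_{0\leq i,l\leq N}.$$
Kronecker's criterion \cite[Chapter~I]{Sal63} states that $f\in K(z)$ if and only if $\Delta_N(f)=0$ for all large $N$. We also need the following classical fact, which goes back to Fatou.

\begin{lemma}\label{lem:fatou}
Let $f(z)=\sum a_nz^n\in\cO_K[[z]]\cap K(z)$ with $\log^+\Vert a_n\Vert=o(n)$. Then the finite poles of $f$ are roots of unity, and $(a_n)$ is eventually quasipolynomial.
\end{lemma}

\begin{proof}
Write $f=P/Q$ with $P,Q\in K[z]$ coprime, and let $L$ be a splitting field of $Q$ over $K$. At every place of $L$ the series $f$ converges in the open unit disk. There we have $P=Qf$, so $Q$ has no zero in that disk. The reciprocal of a root of $Q$ therefore has absolute value at most $1$ at every place of $L$, and so it is a root of unity. The last assertion follows from the partial fraction decomposition of $f$.
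\end{proof}

\subsection{Two estimates from function theory}
We write $t=x+iy$. The first lemma uses the classical Chebyshev polynomial of a circular arc.

\begin{lemma}\label{lem:cheb}
Let $0<\delta\leq1$ and let $m\geq1$ be an integer. There is a function $S(t)=\sum_{u=-m}^m s_ue^{ut}$ with $s_m=1$ such that
$$|S(x+iy)|\leq 2\exp\Bigl(-\frac{m\delta^2}{40}+4m|x|\Bigr)$$
whenever $|y|\leq\pi$ and $\max\{|x|,|y|\}\geq\delta$.
\end{lemma}

\begin{proof}
Let $\epsilon=\delta/(2\pi)$, so that $\epsilon^2\geq\delta^2/40$. Put
$$X(t)=\frac{\cosh(t/2)}{\sqrt{1-\epsilon^2}},\qquad S(t)=2(1-\epsilon^2)^m\,T_{2m}(X(t)),$$
where $T_{2m}$ is the Chebyshev polynomial defined by $T_{2m}(\cosh v)=\cosh(2mv)$. It is even and has leading coefficient $2^{2m-1}$. Since $\cosh^2(t/2)=(e^t+2+e^{-t})/4$, the function $S$ has the required form. If $X(t)=\cosh v$, then
$$|S(t)|\leq2\exp(-m\epsilon^2+2m|\re v|),$$
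so it suffices to find such a $v$ with $|\re v|\leq2|x|$.

In the region described in the statement,
$$|\sinh(t/2)|^2=\sinh^2(x/2)+\sin^2(y/2)\geq|t|^2/\pi^2\geq4\epsilon^2 .$$
Hence $\sinh^2v=(\sinh^2(t/2)+\epsilon^2)/(1-\epsilon^2)$ does not vanish there. So $v$ continues analytically along any path in the region, and
$$\Bigl|\frac{dv}{dt}\Bigr|^2=\frac14\,\frac{|\sinh^2(t/2)|}{|\sinh^2(t/2)+\epsilon^2|}\leq\frac13 .$$
At the points of the region on the imaginary axis we have $X\in[-1,1]$, so $\re v=0$. Any point $x+iy$ of the region can be reached from such a point by a path in the region of length at most $2|x|$. Indeed, if $|y|\geq\delta$ we move horizontally from $iy$. Otherwise $|x|\geq\delta$, and we move horizontally from the nearer of $\pm i\delta$ and then vertically. The bound on $\re v$ follows.
\end{proof}

The second lemma is a case of the two-constants theorem.

\begin{lemma}\label{lem:square}
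Let $R$ be holomorphic near the square $\eta\leq x\leq\eta+w$, $0\leq y\leq w$. Suppose that $|R|\leq B$ on the square and $|R|\leq e^{-k}$ on its bottom side, where $B\geq1$ and $k\geq0$. Then
$$|R(x+iy)|\leq B\exp\Bigl(-\frac{k(x-\eta)}{3w}\Bigr)\qquad(\eta\leq x\leq\eta+w/2,\ \ 0\leq y\leq w/2).$$
\end{lemma}

\begin{proof}
The harmonic function
$$\omega(x,y)=\sin\Bigl(\frac{\pi(x-\eta)}w\Bigr)\frac{\sinh(\pi(w-y)/w)}{\sinh\pi}$$
is at most $1$ on the bottom side and vanishes on the other three sides. By the maximum principle, $\log|R|+k\omega\leq\log B$ on the square. In the stated range, the first factor of $\omega$ is at least $2(x-\eta)/w$ and the second is at least $1/(2\cosh(\pi/2))>1/6$.
\end{proof}

\subsection{Growth and asymptotic expansions}
In this subsection and the next, $F(s)=\sum a_nn^{-s}$ has arbitrary complex coefficients, converges in a half-plane, and continues meromorphically to $\C$ with finitely many poles. The standard theorems of function theory that we use can be found in \cite{Tit39}.

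Dividing \eqref{eq:class} by $t^k$ and letting $t\to0$, with the help of the same inequality for $k+1$, we see that the coefficients of an expansion of class $d$ satisfy
\begin{equation}\label{eq:ck}
|c_k|\leq(Ck^{d-1})^k\qquad(k\geq1).
\end{equation}

\begin{proposition}\label{prop:mellin}
If $d(F)<d<2$, then $h(t)=\sum_{n\geq1}a_ne^{-nt}$ has an expansion of class $d$.
\end{proposition}

\begin{proof}
Fix $b\geq1$ larger than the abscissa of absolute convergence. Let $Q$ be a monic polynomial, of degree $q$ say, such that $G=QF$ is entire. For $w=u+iv$ in the quadrant $u\geq1$, $v\geq0$, put
$$\Phi(w)=w^{-q}\,G(b+1-w)\exp\bigl(-dw(\log w-i\pi/2)\bigr).$$
The exponential factor has modulus $|w|^{-du}\exp(-dv(\pi/2-\arg w))$, and
$$0\leq v(\pi/2-\arg w)\leq u.$$
The function $\Phi$ is bounded on the side $u=1$ by absolute convergence, and on the side $v=0$ because $d(F)<d$. In the quadrant we have $\log^+|\Phi(w)|=O(|w|^{3/2})$. By the Phragm\'en--Lindel\"of theorem for a right angle, $\Phi$ is bounded. Treating $v\leq0$ in the same way, we obtain
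\begin{equation}\label{eq:PL}
|G(b+1-w)|\ll|w|^q(e|w|)^{du}\qquad(u\geq1).
\end{equation}
In particular, $F$ has polynomial growth in vertical strips.

Let $k$ be a large integer; the constants $C_1,C_2,\ldots$ below do not depend on $k$. For $s=\sigma+iv$ with $-k-1/2\leq\sigma\leq-k$, the bound \eqref{eq:PL} gives $|F(s)|\leq C_1^k(k+|v|)^{dk+C_1}$. Since $dk+C_1\leq2k$ and $(1+|v|/k)^{2k}\leq4^ke^{|v|}$, we get
\begin{equation}\label{eq:Fk}
|F(s)|\leq C_2^k\,k^{dk}e^{|v|}.
\end{equation}
In the formula
$$h(t)=\frac1{2\pi i}\int_{\re s=b}\Gamma(s)F(s)t^{-s}\,ds$$
we move the line of integration to $\re s=-k-1/2$, which lies to the left of all poles of $F$. Let $E(t)$ be the sum of the residues of the integrand at the poles of $F$. It has the form required in Definition~\ref{def:class}. Put $c_j=(-1)^jF(-j)/j!$ if $-j$ is not a pole of $F$, and $c_j=0$ otherwise. We have
$$|\Gamma(-k-\tfrac12+iv)|\leq\frac2{k!}\,|\Gamma(\tfrac12+iv)|\ll\frac{e^{-\pi|v|/2}}{k!}.$$
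As $\pi/2>1$, the estimate \eqref{eq:Fk} now yields
$$\Bigl|h(t)-E(t)-\sum_{j\leq k}c_jt^j\Bigr|\leq C_3^kk^{(d-1)k}t^{k+1/2},\qquad |c_k|\leq C_3^kk^{(d-1)k}.$$
This proves \eqref{eq:class} for all large $k$. The finitely many remaining $k$ follow on enlarging $C$.
\end{proof}

\subsection{Growth and zeros}
The next result is used only for Corollary~\ref{cor:zeros}. Its proof compares a function with its reflection in a vertical line, as in Carleman's formula.

\begin{proposition}\label{prop:zeros}
Suppose that $F$ is nonzero and has finite order, and let $n(r)$ be the number of its zeros in $|s|\leq r$. Then
$$d(F)\leq\pi\limsup_{r\to\infty}\frac{n(r)}{r\log r}.$$
\end{proposition}

\begin{proof}
Both sides are unchanged by a translation of $s$. If $a_m$ is the first nonzero coefficient, we may therefore assume that $|m^sF(s)/a_m-1|\leq1/2$ for $\re s\geq-1$. Let $G=QF$, where $Q$ is the monic polynomial whose zeros are the poles of $F$, with multiplicity. Then $G$ is entire, its zeros $\rho=\beta+i\gamma$ are those of $F$ and satisfy $\beta<-1$, and
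\begin{equation}\label{eq:right}
\log|G(s)|=O(1+|s|)\qquad(\re s\geq0).
\end{equation}
Let $D>0$ be such that $n(r)\leq(D/\pi)r\log r$ for all large $r$. We must show that $d(F)\leq D$.

By Hadamard's theorem, $G(s)=e^{p(s)}\prod_\rho(1-s/\rho)e^{s/\rho}$ for a polynomial $p$. Since $\sum|\rho|^{-3/2}<\infty$, the product has modulus at most $\exp(O(|s|^{3/2}))$. So \eqref{eq:right} gives $-\re p(s)\leq O(1+|s|^{3/2})$ in a closed half-plane, which forces $\deg p\leq1$.

For $s$ with real part $\sigma\leq0$, put $s^*=-\bar s$ and
$$g_\rho(s)=\log\Bigl|\frac{s^*-\rho}{s-\rho}\Bigr|=\frac12\log\Bigl(1+\frac{4\sigma\beta}{|s-\rho|^2}\Bigr),\qquad \Lambda(r)=\sum_{|\rho|\leq r}\frac{2|\beta|}{|\rho|^2}.$$
The function $\Lambda$ is nondecreasing and $\Lambda(r)=O(\log^2r)$. Since $|s^*-\rho|\leq|s-\rho|+2|\beta|$, we have
\begin{equation}\label{eq:green}
0\leq g_\rho(s)\leq\min\Bigl\{\frac{2|\beta|}{|s-\rho|},\ \frac{2\sigma\beta}{|s-\rho|^2}\Bigr\}.
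\end{equation}
Let $r$ be large. For $|s|\leq r$, the factors with $|\rho|>r\log r$ contribute
$$O\Bigl(r^2\sum_{|\rho|>r\log r}|\rho|^{-2}\Bigr)=O(r)$$
to $\log|G(s)|$. We subtract the product formulas at $s$ and $s^*$ and apply \eqref{eq:right} at $s^*$. On the half-disk $H=\{|s|\leq r,\ \sigma\leq0\}$ this gives
\begin{equation}\label{eq:reflect}
\log|G(s)|=|\sigma|\,\Lambda(r\log r)-\sum_{|\rho|\leq r\log r}g_\rho(s)+O(r).
\end{equation}
In particular, $\log M_G(r)\leq r\Lambda(r\log r)+O(r)$. It remains to prove that $\Lambda(r)\leq(D+o(1))\log r$.

We integrate \eqref{eq:reflect} over $H$ with respect to area. By Jensen's formula and \eqref{eq:right}, the integral of the left side is at most $\frac23Dr^3\log r+O(r^3)$. The integral of $|\sigma|$ is $\frac23r^3$. By the first bound in \eqref{eq:green}, the integral of $g_\rho$ is at most $4\pi r|\beta|$, so the zeros with $|\rho|\leq r/\log r$ contribute $O(r^3)$ in total. For every $\rho$, the integral of $g_\rho$ is also $O(r^3|\beta|/|\rho|^2)$: use the first bound in \eqref{eq:green} if $|\rho|\leq2r$ and the second if $|\rho|>2r$. Hence there is a constant $A>0$ such that, for all large $r$,
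\begin{equation}\label{eq:Lambda}
\Lambda(r/\log r)\leq D\log r+A+A\bigl(\Lambda(r\log r)-\Lambda(r/\log r)\bigr).
\end{equation}
Let $U$ be large and put
$$x_j=\Lambda\bigl(e^{U+2j\sqrt U}\bigr)-D(U+3U^{3/4})-A.$$
For $0\leq j\leq U^{1/4}$, we apply \eqref{eq:Lambda} with $\log r=U+(2j+1)\sqrt U$. By monotonicity it gives $x_j\leq A(x_{j+1}-x_j)$, that is, $x_{j+1}\geq(1+1/A)x_j$. Since $x_j=O(U^2)$ in this range, we must have $x_0\leq1$. Thus $\Lambda(e^U)\leq(D+o(1))U$, as required.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

We first show that an expansion of class $d$ forces the coefficients to satisfy a monic linear recurrence up to a small error. Integrality plays no role in this step.

\begin{proposition}\label{prop:recurrence}
Let $d\geq1$ and $0<\alpha<1/d$. Let $f(z)=\sum a_nz^n\in\C[[z]]$ with $\log^+|a_n|=O(n^\alpha)$, and suppose that $h(t)=f(e^{-t})$ has an expansion of class $d$. Then there is $c>0$ with the following property. For every large $N$, with $m=\lfloor N/10\rfloor$, there are complex numbers $\lambda_{-m},\ldots,\lambda_m$ such that $\lambda_m=1$ and
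$$\Bigl|\sum_{u=-m}^m\lambda_ua_{j+u}\Bigr|\leq\exp\bigl(-cN^{2/d-1}+O(N^\alpha)\bigr)\qquad(4m\leq j\leq2N).$$
The implied constant does not depend on $N$ or $j$.
\end{proposition}

\begin{proof}
Let $E$, $c_0,c_1,\ldots$ and $C$ be as in \eqref{eq:class}, and put
$$k=\lfloor(N/C)^{1/d}\rfloor,\qquad\delta=\frac k{54N},\qquad\eta=N^{\alpha-1}.$$
Since $\alpha<1/d$, for large $N$ we have
\begin{equation}\label{eq:parameters}
\eta\leq\delta\leq\frac1{54},\qquad 10\,Ck^{d-1}\delta\leq\frac{10}{54}<\frac1e .
\end{equation}
When $n$ exceeds a suitable constant multiple of $N$, we have $|a_n|\leq e^{n\eta/2}$. Hence
\begin{equation}\label{eq:hbound}
|h(t)|\leq\sum_n|a_n|e^{-n\eta}\leq\exp(O(N^\alpha))\qquad(\re t\geq\eta).
\end{equation}

\emph{Step 1: splitting $h$ near the origin.} Put
$$P(t)=E(t)+\sum_{l<k}c_lt^l,\qquad R(t)=h(t)-P(t),$$
where $E$ is continued using the branch $-\pi/2<\arg t<3\pi/2$. Let
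$$\Omega=\{t:\ \im t\geq0,\ \eta\leq|t|\leq10\delta\}.$$
By \eqref{eq:ck} and \eqref{eq:parameters}, we have $|c_lt^l|\leq e^{-l}$ on $\Omega$ for $1\leq l<k$. Therefore
\begin{equation}\label{eq:Pbound}
|P(t)|\leq N^{O(1)}\qquad(t\in\Omega).
\end{equation}
The square $\eta\leq x\leq\eta+6\delta$, $0\leq y\leq6\delta$ lies in $\Omega$. By \eqref{eq:hbound} and \eqref{eq:Pbound}, we have $|R|\leq\exp(O(N^\alpha))$ on this square. By \eqref{eq:class} and \eqref{eq:parameters}, we have $|R|\leq e^{-k}$ on its bottom side. As $k/(18\delta)=3N$, Lemma~\ref{lem:square} gives
\begin{equation}\label{eq:Rbound}
|R(x+iy)|\leq\exp\bigl(-3N(x-\eta)+O(N^\alpha)\bigr)\qquad(\eta\leq x\leq\eta+3\delta,\ 0\leq y\leq3\delta).
\end{equation}

\emph{Step 2: choosing the recurrence.} Let $S$ be given by Lemma~\ref{lem:cheb}, and define the $\lambda_u$ by
$$\sum_{u=-m}^m\lambda_ue^{ut}=e^{2im\delta}S(t-2i\delta).$$
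Then $\lambda_m=1$. The shift by $2i\delta$ will keep our contours away from the possible singularity of $E$ at $0$. Fix $j$ with $4m\leq j\leq2N$, and put $V(t)=e^{jt}\sum_u\lambda_ue^{ut}$. For real $x$ we have $4m|x|+jx\leq3N\max\{x,0\}$. So Lemma~\ref{lem:cheb} gives
\begin{equation}\label{eq:Vbound}
|V(x+iy)|\leq2\exp\Bigl(-\frac{m\delta^2}{40}+3N\max\{x,0\}\Bigr)
\end{equation}
whenever $|y-2\delta|\leq\pi$ and $\max\{|x|,|y-2\delta|\}\geq\delta$.

\emph{Step 3: moving the contour.} Integrating term by term, we have
$$\sum_u\lambda_ua_{j+u}=\frac1{2\pi i}\int_{\eta+i(2\delta-\pi)}^{\eta+i(2\delta+\pi)}h(t)V(t)\,dt .$$
Let $\gamma_0$ be the part of this segment on which $|y-2\delta|\geq\delta$. The remaining part runs from $\eta+i\delta$ to $\eta+3i\delta$. On it we write $h=P+R$, and we move the path to the left for $P$ and to the right for $R$. Precisely, let $\gamma_-$ and $\gamma_+$ be the polygonal paths with vertices
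\begin{align*}
\gamma_-&:\quad\eta+i\delta,\quad-\delta+i\delta,\quad-\delta+3i\delta,\quad\eta+3i\delta,\\
\gamma_+&:\quad\eta+i\delta,\quad\eta+\delta+i\delta,\quad\eta+\delta+3i\delta,\quad\eta+3i\delta .
\end{align*}
The function $P$ is holomorphic in the upper half-plane and $R$ is holomorphic in the right half-plane. By Cauchy's theorem,
$$2\pi i\sum_u\lambda_ua_{j+u}=\int_{\gamma_0}hV\,dt+\int_{\gamma_-}PV\,dt+\int_{\gamma_+}RV\,dt .$$
All three paths have bounded length, and \eqref{eq:Vbound} holds on each of them. On $\gamma_0$ and $\gamma_-$ we have $3N\max\{x,0\}\leq3N\eta=3N^\alpha$. We use \eqref{eq:hbound} on $\gamma_0$, and \eqref{eq:Pbound} on $\gamma_-\subset\Omega$. On $\gamma_+$, the factor $e^{-3N(x-\eta)}$ in \eqref{eq:Rbound} reduces the factor $e^{3Nx}$ in \eqref{eq:Vbound} to $e^{3N^\alpha}$. Each integral is therefore at most $\exp(-m\delta^2/40+O(N^\alpha))$ in modulus. Since $m\delta^2\gg N^{2/d-1}$, the proposition follows.
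\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:onepoint}]
We have $\alpha<2/d-1\leq1/d$, so Proposition~\ref{prop:recurrence} applies. Let $N$ be large, and let $\mathbf r_0,\ldots,\mathbf r_N$ be the rows of the matrix $(a_{i+l})_{0\leq i,l\leq N}$. For all $i$ with $5m\leq i\leq N$, simultaneously replace $\mathbf r_i$ by $\sum_{u=-m}^m\lambda_u\mathbf r_{i-m+u}$. Because $\lambda_m=1$, this is left multiplication by a lower triangular matrix with diagonal entries $1$, and the determinant is unchanged.

At least $N/2$ rows have been replaced. Their entries are the sums in Proposition~\ref{prop:recurrence} with $j=i-m+l$, which lies between $4m$ and $2N$. All other entries have modulus at most $\exp(O(N^\alpha))$. Expanding the determinant into $(N+1)!$ terms, we get
$$|\Delta_N(f)|\leq\exp\Bigl(-\frac c2N^{2/d}+O(N^{1+\alpha})\Bigr).$$
Expanding the original determinant gives $\Vert\Delta_N(f)\Vert\leq\exp(O(N^{1+\alpha}))$. As $1+\alpha<2/d$, the norm of $\Delta_N(f)$ from $K$ to $\Q$ has absolute value less than $1$ for all large $N$. But $\Delta_N(f)\in\cO_K$, so $\Delta_N(f)=0$. Kronecker's criterion and Lemma~\ref{lem:fabry-free} below are all that is left to apply.
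\end{proof}

We record this last step in the form in which it is used again.

\begin{lemma}\label{lem:fabry-free}
If $f=\sum a_nz^n\in\cO_K[[z]]$ satisfies $\log^+\Vert a_n\Vert=o(n)$ and $\Delta_N(f)=0$ for all large $N$, then $f$ is rational, its finite poles are roots of unity, and $(a_n)$ is eventually quasipolynomial.
\end{lemma}

\begin{proof}
By Kronecker's criterion $f\in K(z)$, and Lemma~\ref{lem:fatou} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
Put $f(z)=\sum_{n\geq1}a_nz^n$ and $h(t)=f(e^{-t})$. Suppose that $d(F)<2$. Choose $d$ with $\max\{1,d(F)\}<d<2$, and then $\alpha>0$ with $d(1+\alpha)<2$. By Proposition~\ref{prop:mellin} and Theorem~\ref{thm:onepoint}, the sequence $(a_n)$ is eventually quasipolynomial. This proves the bound in case (iii). In case (i) we have $\log^+M_F(r)=O(r)$, so $d(F)=0$.

Now suppose that $(a_n)$ is eventually quasipolynomial but not eventually zero. Then $F$ is a Dirichlet polynomial plus a linear combination of functions $q^{-s}\zeta(s-j,b/q)$. Hurwitz's formula and Stirling's formula show that $d(F)\leq1$. If $d(F)<1$, then Proposition~\ref{prop:mellin} gives an expansion of $h$ of some class $d<1$. By \eqref{eq:ck} the series $\sum c_jt^j$ is then entire, and by \eqref{eq:class} it equals $h-E$ on $(0,1]$. So $h$ continues holomorphically to $\C\setminus(-\infty,0]$. However, $f$ is rational and has a pole at a root of unity, so $h$ has infinitely many poles on the imaginary axis. This contradiction shows that $d(F)=1$.
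\end{proof}

The examples in part (b) are built from integer polynomials of small height with a zero of high order at $1$. The pigeonhole argument that produces such polynomials is due to Bloch and P\'olya \cite{BP32}.

\begin{lemma}\label{lem:blocks}
Let $N$, $k$ and $H$ be positive integers.
\begin{itemize}
\item[(a)] If $2k\leq N$ and $(H+1)^{N/2}>N^{k^2}$, then there is a nonzero $B\in\Z[z]$ of degree less than $N$, with coefficients bounded in modulus by $H$, that is divisible by $(1-z)^k$.
\item[(b)] Let $B$ be any polynomial with the properties listed in (a), and write $z^NB(z)=\sum_{N\leq n<2N}b_nz^n$. If $\varphi$ is holomorphic near the disk $|x-3N/2|\leq N$ and $|\varphi|\leq M$ on this disk, then
$$\Bigl|\sum_nb_n\varphi(n)\Bigr|\leq2^{1-k}NHM.$$
\end{itemize}
\end{lemma}

\begin{proof}
For $(e_n)_{0\leq n<N}\in\{0,\ldots,H\}^N$ and $0\leq j<k$, the sum $\sum e_nn^j$ takes at most $(H+1)N^k$ values. Since $(H+1)^kN^{k^2}<(H+1)^N$, two different vectors have the same $k$ sums. Their difference is the coefficient vector of a polynomial as in (a).

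In (b) we have $\sum b_nn^j=0$ for $j<k$. So we may subtract from $\varphi$ its Taylor polynomial of degree $k-1$ at $3N/2$. By Cauchy's inequalities, the remainder has modulus at most $M\sum_{j\geq k}2^{-j}$ on $[N,2N]$.
\end{proof}

We shall also use the following estimate. For fixed $c>0$ and $d\geq1$ there is $A>0$ with
\begin{equation}\label{eq:sum}
\sum_{N\geq1}N^{r+1}\exp(-cN^{1/d})\leq(Ar)^{dr}\qquad(r\geq1).
\end{equation}
This holds because $\sum N^{-2}$ converges and the maximum of $x^{r+3}\exp(-cx^{1/d})$ over $x>0$ is $\bigl(d(r+3)/(ce)\bigr)^{d(r+3)}$.

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
For $d=2$ we take
$$\sum_{n\geq1}(-1)^{n-1}n^{-2s}=(1-2^{1-2s})\zeta(2s).$$
Let $d>2$. For every large $k_0$, Lemma~\ref{lem:blocks}(a) with $H=1$ gives a nonzero polynomial $B$ with coefficients in $\{-1,0,1\}$, of degree less than $\lceil k_0^d\rceil$, and divisible by $(1-z)^{k_0}$. Let $k\geq k_0$ be the exact order of its zero at $1$, and put $N=\lceil k^d\rceil$. Write $z^NB(z)=\sum b_nz^n$ and $F_k(s)=\sum b_nn^{-s}$. In this way $F_k$ is defined for infinitely many $k$. On the disk $|x-3N/2|\leq N$ we have $|\log x|\leq\log(13N)$, so Lemma~\ref{lem:blocks}(b) gives
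\begin{equation}\label{eq:upper}
|F_k(s)|\leq2^{1-k}N(13N)^{|s|}\qquad(s\in\C).
\end{equation}
In particular, $F_k\to0$ locally uniformly as $k\to\infty$.

Next we find a point at which $F_k$ is large. Put $R=k\log N$ and
$$W(w)=N^{-w}F_k(-w)=\sum_nb_n(n/N)^w,\qquad\mu(\varrho)=\log\max_{|w-R|\leq\varrho}|W(w)|.$$
Since the order of the zero is exactly $k$, the integer $\sum b_nn^k$ is nonzero. Hence $|W(k)|\geq N^{-k}$, and so $\mu(R)\geq-R$. Also $|W(w)|\leq N2^{|w|}$, so $\mu(2R)\leq4R$. Let $\theta=\log2/\log(2\log N)$. Hadamard's three circles theorem gives
$$\mu(R)\leq\theta\,\mu(R/\log N)+(1-\theta)\,\mu(2R),$$
whence $\mu(R/\log N)\geq-5R/\theta$. So there is $s_k$ with $|s_k+R|\leq R/\log N$ such that
\begin{equation}\label{eq:lower}
\log|F_k(s_k)|\geq R\log N-O(R\log\log N)=(d+o(1))\,|s_k|\log|s_k| .
\end{equation}

We now choose $k_1<k_2<\cdots$ and signs $\epsilon_l\in\{\pm1\}$ inductively. We take $k_l$ so large that the coefficients of $F_{k_l}$ are supported beyond those of $F_{k_{l-1}}$, and that $|F_{k_l}(s_{k_i})|\leq2^{-l}$ for all $i<l$. We then choose $\epsilon_l$ so that
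$$\Bigl|\sum_{i\leq l}\epsilon_iF_{k_i}(s_{k_l})\Bigr|\geq|F_{k_l}(s_{k_l})| .$$
The Dirichlet series $F=\sum_l\epsilon_lF_{k_l}$ has coefficients in $\{-1,0,1\}$. Since $k\geq N^{1/d}-1$ in \eqref{eq:upper}, the estimate \eqref{eq:sum} shows that $F$ is entire and that $\log M_F(r)\leq dr\log r+O(r)$. On the other hand, $|F(s_{k_l})|\geq|F_{k_l}(s_{k_l})|-1$, so \eqref{eq:lower} gives $d(F)\geq d$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:zeros}]
The function $F-c$ is a nonzero Dirichlet series of finite order with finitely many poles. By Theorem~\ref{thm:main}(a), we have $d(F-c)=d(F)\geq2$. Now apply Proposition~\ref{prop:zeros} to $F-c$.
\end{proof}

\section{Concluding Remarks}\label{sec:conclude}

The condition $d(1+\alpha)<2$ joins two endpoints. The P\'olya--Carlson theorem corresponds to $d=1$ and $\alpha\to1$, and Theorem~\ref{thm:main} corresponds to $\alpha\to0$ and $d\to2$. The threshold is correct at every point in between.

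\begin{proposition}\label{prop:sharp}
Let $d>1$ and $\alpha>0$ satisfy $d(1+\alpha)>2$. There is a series $f(z)=\sum a_nz^n\in\Z[[z]]$ that converges in the unit disk and is not rational, such that $\log^+|a_n|=O(n^\alpha)$ and $f(e^{-t})$ lies in the Gevrey class of order $d$ on $[0,1]$.
\end{proposition}

\begin{proof}
Choose $\beta>0$ with $2/d-1<\beta<\min\{\alpha,1/d\}$. For large $k$, put $N=\lceil k^d\rceil$ and $H=\lfloor\exp(N^\beta)\rfloor$. Since $d>1$ and $1+\beta>2/d$, Lemma~\ref{lem:blocks}(a) applies. Let $B$ be the resulting polynomial, and put $f_k(z)=z^NB(z)$. We apply Lemma~\ref{lem:blocks}(b) to $\varphi(x)=x^le^{-xt}$. As $\beta<1/d$, there is $c>0$ such that, for all large $k$,
$$\Bigl|\frac{d^l}{dt^l}f_k(e^{-t})\Bigr|\leq2^{1-k}NH(3N)^l\leq3^lN^{l+1}\exp(-cN^{1/d})\qquad(t\geq0,\ l\geq0).$$
Let $f$ be the sum of the $f_k$ over a sequence of large $k$ along which $N$ at least triples at each step. Then $\log^+|a_n|\leq n^\beta$, and \eqref{eq:sum} gives the Gevrey bounds. The series $f$ is not a polynomial, and it has arbitrarily long runs of zero coefficients. Hence it is not rational.
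\end{proof}

Our arguments do not decide the critical case.

\begin{question}
Does Theorem~\ref{thm:onepoint} fail when $1<d<2$ and $d(1+\alpha)=2$?
\end{question}

For an $L$-function of degree $2$, the term of order $r$ in $\log M_F(r)$ is determined by the conductor. A lower bound for this term would therefore be a lower bound for conductors that needs no functional equation. When $d=2$, the saving in Proposition~\ref{prop:recurrence} is only a constant factor, which is too small for the determinant argument.

\begin{question}
In case (iii) of Theorem~\ref{thm:main}(a), is it always true that
$$\limsup_{r\to\infty}\frac{\log M_F(r)-2r\log r}{r}>-\infty\,?$$
\end{question}

Finally, the essential use of integrality above was to bound a nonzero Hankel determinant from below. We have no such bound for transcendental coefficients.

\begin{question}
Does Theorem~\ref{thm:main}(a) hold for Dirichlet series whose coefficients lie in an arbitrary finite subset of $\C$?
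\end{question}

\end{document}
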